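# Large torsion in unstable homotopy groups: the hyperbolic half of Moore's conjecture and counterexamples to Barratt's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a rationally hyperbolic finite complex has no homotopy exponent at any prime. This is one of the two implications in Moore's conjecture. We also disprove Barratt's exponent conjecture at every prime, by showing that his 1960 upper bound on the growth of torsion is optimal.

## 1. Introduction

A space has a *homotopy exponent at $p$* if a single power of $p$ kills the $p$-torsion in all its homotopy groups. Calculations such as Zhu's [Zh], for two-cell complexes and the Moore spaces $P^n(2^r)$, determine this torsion in a range of degrees. Two classical conjectures predict its behaviour in all degrees.

### Moore's conjecture

A simply connected finite complex $X$ is *elliptic* if $\pi_*(X)\otimes\mathbb Q$ is finite-dimensional, and *hyperbolic* otherwise. Moore conjectured that, for each prime $p$, the space $X$ has an exponent at $p$ if and only if it is elliptic.

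Elliptic complexes have exponents at almost all primes (McGibbon–Wilkerson [MW]). The hyperbolic implication was known for special classes:

- wedges of spheres and most two-cell complexes (Neisendorfer–Selick [NS]);
- torsion-free suspensions at odd primes (Selick [Se]);
- at large primes, spaces of category two (Anick [An]) and spaces with $p$-torsion-free loop homology (Stelzer [St]);
- various polyhedral products and skeleta of Poincaré complexes, often away from finitely many primes [HST, El, BCHST].

We prove it in general, in a quantitative form.

**Theorem A.** *There is an absolute constant $C$ with the following property. Let $X$ be a simply connected finite complex with $\pi_J(X)\otimes\mathbb Q\neq0$. For every prime $p$ and every integer $0\le e\le J/2-C$, infinitely many of the groups $\pi_d(X)$ contain an element of order $p^e$.*

For spheres at odd primes such elements were found by Gray [Gr]. The coefficient $1/2$ is optimal by [CMN].

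**Corollary B.** *A hyperbolic finite complex has no homotopy exponent at any prime. Consequently, for a simply connected finite complex the following are equivalent: it is elliptic; it has an exponent at some prime; it has an exponent at almost all primes.*

### Barratt's conjecture

Let $X$ be a double suspension whose identity map has order $p^r$. Barratt's conjecture asserts that $p^{r+1}\pi_*(X)=0$; see [GW, Y]. It holds for odd-primary Moore spaces [Ne]. The best general result is Barratt's bound ([Ba]; see [Bu, Theorem A.22]): if $X$ is the suspension of an $(s-1)$-connected suspension, then
$$p^{r+k-1}\pi_j(X)=0\qquad\text{for } j\le p^ks .$$

**Theorem C.** *Let $p$ be a prime and $r,k\ge1$, with $p^r\ne2$. There is an integer $D$ such that, for every sufficiently large $s$, there is an $s$-connected finite double suspension $X$ with these properties:*

1. *the identity of $X$ has order $p^r$;*
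2. *$\pi_j(X)$ contains an element of order $p^{r+k}$ for some $j\le p^ks+D$.*

Taking $k=2$ disproves the conjecture, and hence also its stronger versions for maps and for power maps of loop spaces. Taking a wedge over all $k$, with $s\to\infty$, gives more.

**Corollary D.** *For $p^r\neq2$ there is a double suspension of finite type whose identity has order $p^r$ and which has no homotopy exponent at $p$.*

The elliptic implication of Moore's conjecture at the exceptional primes is not settled here. In particular, we do not decide whether $P^n(2)$ has an exponent.

The two parts of the paper are independent and have separate notation.

# Part I. Proof of Theorem A

The proof is a $p$-adic interpolation argument. The power maps of $\mathbb CP^\infty$ let us model spheres by the points $(p^i,\ell^i)$ of an affine plane. If torsion is bounded by $p^e$, a homotopy class at the point $(p^n,\ell^n)$ extends over $s$ further points after multiplication by about $p^{es}$. An eigenvector of an Adams operation must vanish at the new points, and this forces divisibility by $p^{ns}$ at the first point. The role of $\psi^p$ is suggested by Bousfield's work [Bo2].

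In this part a *constant* is a positive integer independent of all data, including $p$. The letter $c$ denotes a constant that may change between occurrences.

## 2. Preliminaries

### 2.1. Localization

Write $K^*$ for reduced $p$-adic complex K-theory. A *K-equivalence* is a map inducing an isomorphism on $K^*$, or equivalently on mod $p$ K-homology. Let $L$ be the corresponding localization of pointed spaces. It preserves finite products, and hence H-spaces.

A *local map* $Y\to Y'$ is an element of $[Y,LY']$. Local maps can be composed and smashed with a space, and they induce maps on $K^*$. K-equivalences, including $p$-localization maps, are invertible as local maps.

Put $P^d=S^{d-1}\cup_{p^N}e^d$. For $d$ large relative to $N$ there is an Adams self-map $v:P^{d+t}\to P^d$ in the stable range, and it is a K-equivalence. We use two known results.

**Bousfield's theorem** [Bo1]. A K-equivalence of connected H-spaces induces an isomorphism on $v_1$-periodic homotopy groups. Applied to $Z\to LZ$, for a connected H-space $Z$, this gives
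$$\operatorname{colim}_k\,[P^{d+kt},Z]\;\cong\;[P^d,LZ].\tag{1}$$

**The Mahowald–Thompson calculation** ([Ma, Th]; tabulated in [Da]). For $d$ even, $v_1^{-1}\pi_{d+1}(S^{d+1})$ has bounded order, and $v_1^{-1}\pi_d(S^{d+1})$ is the sum of a cyclic group and a group of bounded order. The bounded groups vanish for odd $p$. By (1) and the coefficient sequence, for large even $d$,
$$\big|[P^d,L\Omega S^{d+1}]\big|\le c\,p^N.\tag{2}$$

### 2.2. The power maps

Let $\ell$ be a positive primitive root modulo $p^2$ if $p$ is odd, and let $\ell=5$ if $p=2$. Let $\Gamma=\mathbb N^2\times C_2$, with generators $x,y,\tau$ acting on the unit circle by $z\mapsto z^p,z^\ell,z^{-1}$. Then $\Gamma$ acts on
$$S=\Sigma S^1\qquad\text{and}\qquad \mathbf C=SP^\infty S\simeq\mathbb CP^\infty .$$
Put
$$R=\mathbb Z_{(p)}[\tau]/(\tau^2-1),\qquad A=R[x,y]=\mathbb Z_{(p)}[\Gamma],\qquad \epsilon=1+\tau .$$
Note that $\epsilon^2=2\epsilon$.

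Let $\Lambda=K^0(\mathbf C)$ and let $H$ be the Hopf line bundle. By Mahler's theorem, $\mathbb Z_p[[H-1]]$ is the module of measures on $\mathbb Z_p$, with $H^k$ the Dirac measure at $k$. The decomposition $\mathbb Z_p\setminus0=\coprod_m p^m\mathbb Z_p^\times$ gives
$$\Lambda=\mathbb Z_p[[\mathbb Z_p^\times]][[x]]\cdot(H-1).$$
Thus $\Lambda$ is the completion of the Noetherian ring $A$ at an ideal containing $p$. In particular it is flat over $A$. The Adams operation $\psi^\ell$ acts on $\Lambda$ as $y$. For even $i>0$ there is a surjection
$$\Lambda\to\mathbb Z_p,\qquad (x,y,\tau)\mapsto(p^i,\ell^i,1).\tag{3}$$

### 2.3. From modules to spaces

Let $\mathbb A=\mathbb S_{(p)}[\Gamma]$. For an $\mathbb A$-module $B$, write $C_*B=H\mathbb Z\wedge B\in D(A)$. Call $B$ *small* if it is a finite cell module with cells in dimensions $[-5,5]$.

**Lemma 2.1.** *If $B$ is small and $\mathbf N$ is a $(-5)$-connective $\mathbb A$-module, then a constant kills the kernel and cokernel of*
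$$[B,\mathbf N]_{\mathbb A}\to\operatorname{Hom}_{D(A)}(C_*B,C_*\mathbf N).$$

*Proof.* The fibre of $\mathbf N\to H\mathbb Z\wedge\mathbf N$ is $\tau_{\ge1}\mathbb S\wedge\mathbf N$. Its homotopy groups in degrees at most $5$ are killed by $\prod_{j=1}^{10}|\pi_j\mathbb S|$. Now use the skeletal filtration of $B$, which has at most eleven layers. ∎

Fix an even integer $a\ge20$. By the Freudenthal theorem, $\Sigma^aB$ desuspends uniquely, for small $B$, to a pointed $\Gamma$-complex with cells $\Gamma_+\wedge S^j_{(p)}$, where $|j-a|\le5$. Maps of small modules also desuspend uniquely. For a pointed $\Gamma$-space $Y$ define the *spaces*
$$\mathcal R(B;Y)=\Sigma^aB\wedge_\Gamma Y,\qquad \mathcal RB=\mathcal R(B;\mathbf C).$$
Elements of $A$ give self-maps of $\mathcal RB$, which commute with the maps induced by module maps.

Suppose $B$ is the Koszul module $\mathbb A/(\underline\alpha)$ on a regular sequence in $A$, shifted so that its top cell has dimension $2$. Since $\Lambda$ is flat, the spectral sequence of the cell filtration collapses, and
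$$K^0(\mathcal RB)=\operatorname{Ext}^2_A(C_*B,\Lambda)=\Lambda/(\underline\alpha),\qquad K^1(\mathcal RB)=0.\tag{4}$$
The first identification is natural in $B$. The quotient map from $\Lambda$ is induced by the projection $\mathcal RB\to\Sigma^{a+2}\mathbf C$. Hence $\psi^\ell$ acts on (4) as $\ell^{a/2+1}y$.

## 3. Models for spheres

For even $i\ge4$ put
$$B_i=\mathbb A/(x-p^i,\,y-\ell^i),\qquad A_i=C_*B_i=A/(x-p^i,\,y-\ell^i),\qquad d_i=2i+a+2 .$$

**Proposition 3.1.** *For $a\ge22$ there are local maps $\sigma_i:S^{d_i}\to\mathcal RB_i$ and $\rho_i:\mathcal RB_i\to S^{d_i}$ with $\sigma_i\rho_i=c\,\epsilon$.*

*Proof.* Every map below can be constructed for $a-2$ and then suspended twice. We may therefore treat composition as bilinear.

*Step 1: an equivariant Bott map.* The multiplication $S\times\mathbf C\to\mathbf C$ is $\Gamma$-equivariant. The Hopf construction is natural, so it gives a map $\Sigma S\wedge\mathbf C\to\Sigma\mathbf C$ in the homotopy theory of $\Gamma$-spaces. Nonequivariantly this is Toda's map [To]. Iterating and restricting gives
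$$b:\Sigma F\to\Sigma\mathbf C,\qquad F=S^{\wedge(i-1)}\wedge SP^2S\simeq\Sigma^{2i-2}\mathbb CP^2 .$$
Up to sign and Bott periodicity, $b^*$ sends $H^{\pm1}-1$ to $H^{\pm1}-1\in K^0(\mathbb CP^2)$. These two classes generate, so $b^*:\Lambda\to K^0(F)$ is onto.

*Step 2: a splitting.* Let
$$\langle k\rangle=\tfrac{k+k^2}2+\tfrac{k-k^2}2\,\tau\in R .$$
This element takes the value $k$ at $\tau=1$ and $k^2$ at $\tau=-1$. Put
$$\alpha=p^{i-1}\langle p\rangle,\qquad\gamma=\ell^{i-1}\langle\ell\rangle,\qquad\widetilde B=\mathbb A/(x-\alpha,\,y-\gamma).$$
Since $\tau$ acts as $1$ on $H_{2i}F$ and as $-1$ on $H_{2i+2}F$, both $x-\alpha$ and $y-\gamma$ vanish on $\widetilde H_*F$. We claim that the projection $\mathcal R(\widetilde B;F)\to\Sigma^{a+2}F$ has a section.

This is a stable question. Stable self-maps of $\mathbb CP^2$ are detected by homology, and $12$ kills the stable group $[\Sigma\mathbb CP^2,\mathbb CP^2]$. So the cofibre $G$ of $y-\gamma:F\to F$ splits as $F\vee\Sigma F$. An $\mathbb A$-endomorphism of $F$ that vanishes on homology induces an endomorphism of $G$ of the form
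$$G\to\Sigma F\to F\to G .$$
Endomorphisms of this form make up a group $\mathcal I$ with $12\,\mathcal I=0$ and $\mathcal I^2=0$.

Write $x=x_1\cdots x_{i-1}x'$, where each term is the $\Gamma$-map acting by $x$ on one smash factor of $F$. On $G$ we have $x_k-p\in\mathcal I$ and $x'-\langle p\rangle\in\mathcal I$. Since $i\ge4$, we have $p^{i-2}\mathcal I=0$ after $p$-localization. Hence $x_1\cdots x_{i-1}=p^{i-1}$ and $x=\alpha$ on $G$. So $G/(x-\alpha)\to\Sigma G\to\Sigma^2F$ has a section, as claimed.

Compose the section with the map induced by $b$ to obtain
$$\kappa:\Sigma^{a+2}F\to\mathcal R(\widetilde B;F)\to\mathcal R\widetilde B .$$
By (4), $\kappa^*$ is the surjection $\Lambda/(x-\alpha,y-\gamma)\to K^0(F)\cong\mathbb Z_p^2$ induced by $b^*$. Its source is a completion of $R$, so it is generated by two elements over $\mathbb Z_p$. Therefore $\kappa$ is a K-equivalence.

*Step 3: passing to the bottom sphere.* Both $A_i$ and $C_*\widetilde B$ are free of rank one over $R$. Multiplication by $\epsilon$ defines an $A$-linear map between them in each direction, with composite $2\epsilon$. By Lemma 2.1 there are maps $\phi:B_i\to\widetilde B$ and $\chi:\widetilde B\to B_i$ with $\chi\phi=c\,\epsilon$.

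The map $h=\mathcal R(\chi)\kappa$ factors through $\mathcal R(B_i;F)$. This space has cells in dimensions $d_i-2,\dots,d_i+2$. Its homology in degree $d_i+2$ vanishes, because $x-p^i$ is injective on $H_{2i+2}F$. So a constant $c'$ kills its homotopy group in that degree.

On $\Sigma^{a+2}F=S^{d_i}\cup_\eta e^{d_i+2}$ we can write $2=\iota\pi+\iota'\pi'$, where $\iota\pi$ factors through $S^{d_i}$ and $\iota'\pi'$ factors through $S^{d_i+2}$. Since $c'h\iota'=0$, we have $2c'h=c'h\iota\pi$. Put $\sigma_i=c'h\iota$ and $\rho_i=\pi\kappa^{-1}\mathcal R(\phi)$. Then $\sigma_i\rho_i=2c'\,\mathcal R(\chi\phi)$, as required. ∎

From now on let $a\ge24$. Apply the proposition with $a-2$ and smash with $S^1\cup_{p^N}e^2$. This gives local maps
$$P^{d_i}\xrightarrow{\ \bar\sigma\ }\mathcal R(\Sigma^{-1}B_i/p^N)\xrightarrow{\ \bar\rho\ }P^{d_i},\qquad\bar\sigma\bar\rho=c\,\epsilon .\tag{5}$$

## 4. Interpolation

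**Theorem 4.1.** *Let $Z$ be a connected H-space, $\zeta\in\pi_{2m}(Z)$ and $f\in K^0(Z)$. Suppose that $\psi^\ell f=\ell^mf$ and $\zeta^*f\ne0$. If $p^e$ kills the $p$-torsion of $\pi_d(Z)$ for all sufficiently large $d$, then $e\ge m-c$.*

We may assume $m\ge18$. Choose $a\in\{24,26\}$ so that $n=m-a/2-1$ is even. Then $n\ge4$ and $d_n=2m$. Define an $\mathbb A$-module and a functor on $D(A)$ by
$$\mathbf N=\Sigma^{-a}\Sigma^\infty\tau_{\ge a-5}\operatorname{Map}_*(\mathbf C,LZ),\qquad T(M)=\operatorname{Hom}_{D(A)}(M,C_*\mathbf N).$$
For small $B$, adjunction and the Freudenthal theorem give $[\mathcal RB,LZ]=[B,\mathbf N]_{\mathbb A}$. By Lemma 2.1, a constant kills the kernel and cokernel of the natural $A$-linear map
$$[\mathcal RB,LZ]\to T(C_*B).\tag{6}$$

Let $Q=A/(x,\,y-w,\,p^N)$ with $w\in\mathbb Z_{(p)}$ and $N\ge4$. Call an even integer $i>N$ *admissible* if $\ell^i\equiv w\pmod{p^N}$. For such $i$ we have $A_i/p^N=Q$, with connecting map $\delta_i:Q[-1]\to A_i$.

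The next lemma is the only place where the torsion hypothesis is used.

**Lemma 4.2.** *There is a constant $c_1$ with the following property. If admissible integers exist and $U\subset T(Q[-1])$ is finite, then for some admissible $i$,*
$$c_1p^e\epsilon\,U\subset\operatorname{im}\big(\delta_i^*:T(A_i)\to T(Q[-1])\big).$$

*Proof.* Choose an admissible $i'$ so large that $P^{d_{i'}}$ has an Adams map $v$. After replacing $v$ by an iterate, each $v^k$ has source $P^{d_i}$ for an admissible $i$.

Let $B'=\Sigma^{-1}B_{i'}/p^N$, so that $C_*B'=Q[-1]$. Take $\bar\sigma,\bar\rho$ as in (5) for $i'$. By Lemma 2.1, a constant multiple of $\delta_i$ is realized by a map $\Delta:B'\to B_i$. By (6), it suffices to prove the following: for each $u:\mathcal RB'\to LZ$ and all large $k$, the map $c\,p^e\epsilon u$ factors through $\mathcal R(\Delta)$.

By (1), for large $k$ the map $u\bar\sigma v^k:P^{d_i}\to LZ$ lifts to $Z$. The restriction of the lift to the bottom cell is $p$-torsion, so $p^e$ kills it when $k$ is large. Thus
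$$p^eu\bar\sigma v^k=zq,\tag{7}$$
where $q:P^{d_i}\to S^{d_i}$ is the pinch map and $z\in\pi_{d_i}(Z)$.

We compare $q$ with the local map
$$q'=\rho_i\,\mathcal R(\Delta)\,\bar\sigma v^k:P^{d_i}\to S^{d_i}.$$
We have $\sigma_iq'v^{-k}\bar\rho=c\,\epsilon\,\mathcal R(\Delta)$. By (4), this composite has image $c\,\epsilon\,\Lambda/(x,y-w,p^N)$ on $K^0$. By (3), that image has order at least $p^N/c$. So the cyclic image of $q'^*$ has order at least $p^N/c$.

Let $E:S^{d_i}\to\Omega S^{d_i+1}$ be the suspension map. It is onto on $K^0$, so $Eq'$ has order at least $p^N/c$. By (2), $Eq'$ generates a subgroup of bounded index in $[P^{d_i},L\Omega S^{d_i+1}]$. Hence $c\,Eq=\mu\,Eq'$ for a constant $c$ and some integer $\mu$.

Since $Z$ is an H-space, $z$ extends over the James construction $\Omega S^{d_i+1}$. So $c\,zq=\mu\,zq'$, and (7) gives
$$c\,p^eu\bar\sigma v^k=\mu\,z\rho_i\mathcal R(\Delta)\bar\sigma v^k .$$
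Precompose with $v^{-k}\bar\rho$. This operation is additive because $LZ$ is an H-space. By (5), and since $\epsilon$ commutes with $\mathcal R(\Delta)$, the result is the required factorization. ∎

*Proof of Theorem 4.1.* Let $\zeta_0=\zeta\rho_n:\mathcal RB_n\to LZ$ and $\lambda_0=\zeta_0^*f\in K^0(\mathcal RB_n)$. The image of $\rho_n^*$ is a cyclic $\mathbb Z_p$-module containing $c\,\epsilon K^0(\mathcal RB_n)$. Since $\zeta^*f\ne0$, it follows from (3) that
$$\epsilon\lambda_0\ \text{has infinite order.}\tag{8}$$

We construct even integers $n=i_0<i_1<\cdots$ and polynomials $g_s\in\mathbb Z_{(p)}[x]$ with $g_s(p^{i_j})=\ell^{i_j}$ for $j\le s$. Put
$$h_s=\prod_{j=0}^s(x-p^{i_j}),\qquad M_s=A/(h_s,\,y-g_s)\cong R[x]/(h_s).$$
Multiplication by $x-p^{i_{s+1}}$ will embed $M_s$ in $M_{s+1}$. We also construct $\xi_s\in T(M_s)$ such that $\xi_{s+1}$ restricts to $c_1p^e\epsilon\,\xi_s$.

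Start with $g_0=\ell^n$, so that $M_0=A_n$, and let $\xi_0$ be the image of $\zeta_0$ under (6).

For the inductive step put $N=i_0+\dots+i_s$ and $w=g_s(0)$, and let $Q$ be as above. Then $w\equiv g_s(p^n)=\ell^n\pmod{p^n}$. The closure of $\ell^{2\mathbb Z}$ contains $\ell^n(1+p^n\mathbb Z_p)$, so admissible integers exist. The group $\operatorname{Ext}^1_A(Q,M_s)$ is finite. Apply Lemma 4.2 to
$$U=\{\upsilon^*\xi_s\ :\ \upsilon\in\operatorname{Hom}_{D(A)}(Q[-1],M_s)\},$$
and let $i_{s+1}=i$ be the integer obtained.

Since $i>N$, the number $h_s(p^i)$ is a unit times $p^N$, and $g_s(p^i)\equiv w\equiv\ell^i\pmod{p^N}$. So
$$g_{s+1}=g_s+\frac{\ell^i-g_s(p^i)}{h_s(p^i)}\,h_s$$
has coefficients in $\mathbb Z_{(p)}$. Multiplication by $x-p^i$ and by $h_s$ gives an exact sequence of $A$-modules
$$0\to M_s\oplus A_i\to M_{s+1}\to Q\to0 .$$
The $A_i$-component of its connecting map is a unit times $\delta_i$, because $A_i\to M_{s+1}/M_s=A_i$ is multiplication by $h_s(p^i)$. The exact sequence
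$$T(M_{s+1})\to T(M_s)\oplus T(A_i)\to T(Q[-1])$$
and the choice of $i$ now provide $\xi_{s+1}$. This completes the induction.

Fix $s$ and let $B=\mathbb A/(h_s,y-g_s)$. This module is small for every $s$. Realize constant multiples of $\xi_s$ and of the inclusion $M_0\to M_s$ by maps $\xi:\mathcal RB\to LZ$ and $j:B_n\to B$. Put $\lambda=\xi^*f\in\Lambda\otimes_AM_s$. Modulo torsion,
$$\mathcal R(j)^*\lambda=c\,(c_1p^e\epsilon)^s\lambda_0 .\tag{9}$$

The equation $\psi^\ell f=\ell^mf$ gives $(y-\ell^n)\lambda=0$. The numbers $\ell^{i_j}$ are distinct, so the kernel of $y-\ell^n$ on $M_s$ is $k_sM_s$, where
$$k_s=\prod_{j=1}^s(x-p^{i_j}).$$
By flatness of $\Lambda$, the element $\lambda$ is a multiple of $k_s$. On $K^0(\mathcal RB_n)$ the polynomial $k_s$ acts as $k_s(p^n)$, which is a unit times $p^{ns}$.

By (9), therefore, $c\,(2c_1p^e)^s\epsilon\lambda_0$ is divisible by $p^{ns}$ modulo torsion, for every $s$. The $\mathbb Z_p$-module $K^0(\mathcal RB_n)$ is finitely generated and does not depend on $s$. Using (8) and letting $s\to\infty$, we obtain
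$$n\le e+\log_2(2c_1).$$
Since $n\ge m-14$, the theorem follows. ∎

*Proof of Theorem A.* We may assume $J\ge4$. Choose $\zeta\in\pi_{J-1}(\Omega X)$ of infinite order. By the Milnor–Moore theorem its rational Hurewicz image is nonzero.

The stable Eilenberg–Moore tower consists of maps $\Sigma^\infty\Omega X\to T_k$, where $T_k$ is built from the spectra $\Sigma^{-j}X^{\wedge j}$ with $1\le j\le k$. Since $X$ is simply connected, the connectivity of these maps tends to infinity (see [Ar]). Since $X$ is finite, each $T_k$ is a finite spectrum. For large $k$, the class $\zeta$ is nonzero in $H_{J-1}(T_k;\mathbb Q)$. By Serre's finiteness theorem there is then a stable map $\Omega X\to T_k\to S^{J-1}$ of nonzero degree on $\zeta$.

If $J$ is odd, put $Z=\Omega X$ and $2m=J-1$. If $J$ is even, put $Z=\Omega^2_0X$ and $2m=J-2$, and precompose with the evaluation map $\Sigma Z\to\Omega X$. In both cases we obtain a stable map $Z\to S^{2m}$ of nonzero degree on a class in $\pi_{2m}(Z)$.

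Let $f$ be the pullback of a generator of $K^0(S^{2m})$. The operation $\psi^\ell$ is stable $p$-adically, so $\psi^\ell f=\ell^mf$. If only finitely many groups $\pi_d(X)$ contain an element of order $p^e$, with $e\geq 1$, then Theorem 4.1 gives $e-1\ge J/2-1-c$. Take $C=c+1$. ∎

Corollary B follows from Theorem A and [MW].

# Part II. Proof of Theorem C

Put $n=p^k$, $q=p^r$ and $G=\Sigma_n$, and let $\rho$ be the permutation representation. All $G$-spectra are Borel $G$-spectra. Call one *finite free* if it is built from finitely many shifts of $G_+$. Finite free $G$-spectra are compact. They are closed under duality and under smashing with $G$-spectra whose underlying spectrum is finite.

We first find an equivariant map of order at least $nq$. We then show that suitable smash powers turn such maps into homotopy classes. Finally we lift these classes through the Goodwillie tower.

## 5. An algebraic class of large order

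Let $\mathsf L$ be a $\mathbb Z_{(p)}G$-lattice whose restriction to $\Sigma_{n-1}$ is free of rank one. Let $\mathsf C$ be the complex $\mathbb Z_{(p)}\xrightarrow{q}\mathbb Z_{(p)}$ in degrees $1,0$.

**Proposition 5.1.** *If an integer $m$ kills the inclusion $\mathsf L\to\mathsf L\otimes\mathsf C^{\otimes n}$ in $D(\mathbb Z_{(p)}G)$, then $nq$ divides $m$.*

*Proof.* The target has terms $A_i=\mathsf L\otimes\bigwedge^i\rho$ and differential $q\partial$, where $\partial$ is the Koszul differential. The module $A_1$ is induced from $\mathsf L|_{\Sigma_{n-1}}$, so $A_1\cong\mathbb Z_{(p)}G$. Multiplication by $i$ on $A_i$ factors through the free module $A_1\otimes\bigwedge^{i-1}\rho$. Since $\mathsf L$ is a lattice and free modules are coinduced,
$$i\cdot\operatorname{Ext}^j_G(\mathsf L,A_i)=0\qquad(j>0).\tag{10}$$

Let $(P_\bullet,\delta)$ be a finitely generated projective resolution of $\mathsf L$, with augmentation $\varepsilon$. A null-homotopy consists of maps $f_i:P_{i-1}\to A_i$ with
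$$q\partial f_1=m\varepsilon,\qquad q\partial f_{i+1}+f_i\delta=0\quad(i\ge1).$$
Define fractional ideals
$$\mathfrak c_i=\sum_{j=i}^n q^{j-i}\,\frac{i!}{j!}\,\mathbb Z_{(p)} .$$
By descending induction we find $f_i'\in\mathfrak c_i\operatorname{Hom}_G(P_{i-1},A_i)$ with $f_i'\delta=0$ and $\partial f_i'=\partial f_i$. Take $f_n'=f_n$. Given $f'_{i+1}$, use (10) to write $f'_{i+1}=s\delta$ with
$$s\in\tfrac1{i+1}\,\mathfrak c_{i+1}\operatorname{Hom}_G(P_{i-1},A_{i+1}).$$
Then $f_i'=f_i+q\partial s$ has the required properties.

The $p$-adic valuation of $j!$ is at most $j-1$, so $\mathfrak c_1=\mathbb Z_{(p)}$. Thus $f_1'$ descends to an integral $G$-map $g:\mathsf L\to A_1$ with $q\partial g=m$. Every $G$-endomorphism of $\mathbb Z_{(p)}G$ has trace divisible by $n!$. Hence $n!$ divides
$$\operatorname{tr}(g\partial)=\operatorname{tr}(\partial g)=(m/q)(n-1)!$$
in $\mathbb Z_{(p)}$, and so $nq$ divides $m$. ∎

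The last step is the classical trace computation for Lie idempotents.

## 6. Smash powers detect Hurewicz classes

**Theorem 6.1.** *Let $K,Z$ be finite free $G$-spectra. Suppose that $\xi\in\pi_0(K\wedge Z)_{hG}$ has nonzero Hurewicz image with $\mathbb Z_{(p)}$ coefficients. Then there are a finite spectrum $Y$, an integer $w$ and a $G$-map $\phi:\Sigma^wK\to Y^{\wedge n}$ such that $\phi_*\xi\ne0$ in $\pi_w(Y^{\wedge n}\wedge Z)_{hG}$.*

*Proof.*

**Step 1: a combinatorial model for $K$.** We may shift $K$ and $Z$ in opposite directions. We may also replace $K$ by a finite free $G$-spectrum of which it is a retract.

A suspension of $K$ is the suspension spectrum of a finite pointed $G$-complex $B_0$. By compactness it is a retract of $EG^{(l)}_+\wedge B_0$ for a finite skeleton $EG^{(l)}$, and hence of $\Sigma^\infty_+(EG^{(l)}\times B_0)$. So assume $K=\Sigma^\infty_+B$ for a finite free $G$-polyhedron $B$.

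The next construction is a version of the universality of Hom-complexes [Cs, DS]. Let
$$A=B\times_G\{1,\dots,n\}\to B/G$$
be the associated $n$-sheeted cover. Let $\mathcal E\subset A^2$ be the compact set of pairs of distinct points in a common fibre. Then $B$ is identified equivariantly with
$$\{y\in A^n:(y_i,y_j)\in\mathcal E\text{ for all }i\ne j\}.$$
Choose an invariant neighbourhood $U$ of $B$ in $A^n$ that retracts equivariantly onto $B$. Give $A^2$ the maximum metric, and write $\mathcal E_\delta$ for the closed $\delta$-neighbourhood of $\mathcal E$. For small $\delta$, the set $\mathcal E_{2\delta}$ misses the diagonal, and every tuple whose pairs all lie in $\mathcal E_{2\delta}$ belongs to $U$.

Triangulate $A$ with mesh less than $\delta$. Let $V$ be the set of unordered pairs $\{y,y'\}$ of vertices with $(y,y')\notin\mathcal E_\delta$, allowing $y=y'$. For a simplex $\sigma$, let $\omega(\sigma)\subset V$ consist of the pairs that contain a vertex of $\sigma$. Then $\omega(\sigma)$ and $\omega(\sigma')$ are disjoint exactly when all vertex pairs of $\sigma\times\sigma'$ lie in $\mathcal E_\delta$.

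Let $B'\subset A^n$ be the union of the cells $\sigma_1\times\dots\times\sigma_n$ for which the sets $\omega(\sigma_i)$ are pairwise disjoint. Then $B'$ is a free $G$-complex and $B\subset B'\subset U$. So we may assume $K=\Sigma^\infty_+B'$.

Let $\mathcal Q$ be the poset of nonempty simplices of $A$, with an arrow $\sigma\to\sigma'$ when $\sigma'\subset\sigma$. Let $\mathcal P\subset\mathcal Q^n$ be the poset of cells of $B'$. It is closed under outgoing arrows. For an equivariant diagram of spectra $\mathcal H$ on $\mathcal Q^n$, put
$$\Psi(\mathcal H)=\big((\operatorname{hocolim}\mathcal H)\wedge Z\big)_{hG}.$$
This spectrum is built from a fixed finite collection of shifts of the values of $\mathcal H$. So there is an integer $b$ with the following property:

> (∗) For any $w$, a map of equivariant diagrams that is objectwise an isomorphism on $\pi_j$ for $|j-w|\le b$ induces an isomorphism on $\pi_w\Psi$.

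Enlarge $b$ so that the finite spectrum $(K\wedge Z)_{hG}$ has cells in dimensions strictly between $-b$ and $b$.

**Step 2: a solution over Morava E-theory.** Write $V=\{1,\dots,m\}$. Choose $i_1<\dots<i_m<i_{m+1}=h$ so that the numbers $d_s=2(p^{i_s}-1)$ satisfy
$$d_s>b+n(d_1+\dots+d_{s-1})\qquad(1\le s\le m+1).\tag{11}$$
Let $E$ be the Lubin–Tate $E_\infty$-ring of the height $h$ Honda formal group over $\mathbb F_{p^h}$ [GH]. Let $R$ be its homotopy fixed points under $\mathbb F_{p^h}^\times$, and put $\mathbb W=W(\mathbb F_{p^h})$. Then
$$\pi_*R=\mathbb W[v_1,\dots,v_{h-1},v_h^{\pm1}]^\wedge_{(p,v_1,\dots,v_{h-1})},$$
and $\pi_*E$ is free over $\pi_*R$. Put $t_s=v_{i_s}$ for $s\le m$, and $w=d_1+\dots+d_m$.

Let $\mathrm{FI}$ be the category of finite sets and injections. Its opposite is the free symmetric monoidal $\infty$-category on an object with a map to the unit. So the maps $t_s:\Sigma^{d_s}R\to R$ determine a symmetric monoidal functor
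$$\Theta:(\mathrm{FI}^{\mathrm{op}})^m\to\mathrm{Mod}_R,\qquad\Theta(S_1,\dots,S_m)\simeq\Sigma^{\sum|S_s|d_s}R .$$
Regard a subset of $V$ as an $m$-tuple of sets with at most one element. Define the perfect $R$-module
$$Y=\operatorname*{hocolim}_{\sigma\in\mathcal Q}\Theta(\omega(\sigma)).$$
Then $Y^{\otimes_Rn}$ is the homotopy colimit of the equivariant diagram
$$\mathcal H(\sigma_1,\dots,\sigma_n)=\Theta\big(\omega(\sigma_1)\sqcup\dots\sqcup\omega(\sigma_n)\big).$$

On $\mathcal P$, the argument of $\Theta$ lies in the full subcategory of tuples of sets with at most one element. That subcategory has initial object $V$. We therefore get an equivariant map $\mathcal H_0\to\mathcal H$, where $\mathcal H_0$ is constant with value $\Theta(V)=\Sigma^wR$ on $\mathcal P$ and is zero elsewhere. The diagram $\mathcal H_0$ is left Kan extended from $\mathcal P$, so its homotopy colimit is $\Sigma^wR\wedge K$. This gives a $G$-map
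$$\phi:\Sigma^wK\to\Sigma^wR\wedge K\to Y^{\otimes_Rn}.$$

To show that $\phi_*\xi\ne0$, let $R'$ be the quotient $R$-module by the regular sequence consisting of the $t_s^2$ and the remaining $v_i$ with $0<i<h$. Thus
$$\pi_*R'=\mathbb W[t_1,\dots,t_m,v_h^{\pm1}]/(t_1^2,\dots,t_m^2).$$
For an object of $\mathcal Q^n$, let $e_s$ be the number of indices $i$ with $s\in\omega(\sigma_i)$. The homotopy of $R'\otimes_R\mathcal H$ at this object has a $\mathbb W$-basis in degrees
$$\sum_s(e_s+f_s)d_s+l\,d_{m+1},\qquad f_s\in\{0,1\},\quad l\in\mathbb Z .$$
By (11), such a degree is within $b$ of $w$ only if $l=0$ and $e_s+f_s=1$ for all $s$. This happens only on $\mathcal P$. There the unique such basis element is the image of the generator of $R'\otimes_R\mathcal H_0$.

Apply (∗), and use that $\pi_jR'=0$ for $0<|j|\le b$. We obtain
$$\pi_w\Psi(R'\otimes_R\mathcal H)\cong\pi_0\big(R'\wedge(K\wedge Z)_{hG}\big)\cong H_0\big((K\wedge Z)_{hG};\mathbb W\big).$$
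The image of $\phi_*\xi$ is the Hurewicz image of $\xi$, which is nonzero.

Now extend scalars from $R$ to $E$. Since $\pi_*E$ is free over $\pi_*R$, we have a perfect $E$-module $Y$ and a $G$-map $\phi:\Sigma^wK\to Y^{\otimes_En}$ with $\phi_*\xi\ne0$.

**Step 3: making $Y$ torsion.** Let $u_0=p,u_1,\dots,u_{h-1}$ generate the maximal ideal $\mathfrak m$ of $\pi_0E$. Put
$$Y_N=Y\otimes_EE/(u_0^N,\dots,u_{h-1}^N).$$
The ring $E$ is derived complete with respect to this list of generators repeated $n$ times. Since $Y$ is perfect, $Y^{\otimes_En}\simeq\lim_NY_N^{\otimes_En}$.

The functor $(-\wedge Z)_{hG}$ preserves limits because $Z$ is finite free. The spectra $(Y_N^{\otimes_En}\wedge Z)_{hG}$ have finite homotopy groups, so there is no $\lim^1$ term. Hence $\phi_*\xi$ remains nonzero for some $N$. Replace $Y$ by this $Y_N$. As a spectrum it is now built from finitely many shifts of the Morava K-theory $K(h)$.

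**Step 4: descent to the sphere.** We have, equivariantly,
$$Y^{\otimes_En}=Y^{\wedge n}\otimes_{E^{\wedge n}}E .$$
The functor $Y^{\wedge n}\otimes_{E^{\wedge n}}-$ inverts $K(h)$-equivalences, because each term of the bar construction has $Y$ as a smash factor.

Let $\mathcal O=L_{K(h)}E^{\wedge n}$. By [DH], $\pi_*\mathcal O$ is the ring of continuous functions $\mathbb G^{n-1}\to\pi_*E$, where $\mathbb G$ is the extended Morava stabilizer group. The multiplication $\mathcal O\to E$ is evaluation at the identity.

Choose a cofinal decreasing sequence $e_j$ of idempotents mapping to $1\in\pi_0E$. By multiplying conjugates we may take them $G$-invariant. The map
$$\operatorname{colim}_j\mathcal O[e_j^{-1}]\to E$$
is an equivalence modulo $\mathfrak m$, since a germ of a locally constant function is determined by its value. It is therefore a $K(h)$-equivalence.

Each $\mathcal O[e_j^{-1}]$ is an equivariant direct factor of $\mathcal O$. So $Y^{\wedge n}\to Y^{\otimes_En}$ is a filtered colimit of maps out of $Y^{\wedge n}$ that have equivariant sections. By compactness of $K$, the map $\phi$ lifts to $Y^{\wedge n}$.

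Finally, write the spectrum $Y$ as a filtered colimit of finite spectra $Y_\alpha$. By compactness again, $\phi$ lifts to some $Y_\alpha^{\wedge n}$. The lifted class is nonzero because its image is nonzero. ∎

We also need a form of James periodicity.

**Lemma 6.2.** *Let $f:W\to Z$ be a map of finite free $G$-spectra. There is $N_0$ such that $S^{N\rho}\wedge f$ is equivalent to $S^{Nn}\wedge f$ whenever $N$ is a positive multiple of $N_0$.*

*Proof.* By compactness, for large $l$ the projections $EG^{(l)}_+\wedge W\to W$ and $EG^{(l)}_+\wedge Z\to Z$ have sections that commute with $f$ up to homotopy.

The flat bundle $\rho$ over the finite complex $EG^{(l+1)}/G$ has torsion reduced KO-class. So some multiple $N_0\rho$ is trivial. For $N$ divisible by $N_0$, a trivialization gives a $G$-map $EG^{(l+1)}_+\wedge S^{Nn}\to S^{N\rho}$ that is an equivalence on each fibre.

Composing with the sections gives compatible maps $S^{Nn}\wedge W\to S^{N\rho}\wedge W$ and $S^{Nn}\wedge Z\to S^{N\rho}\wedge Z$. They are equivalences because $EG^{(l)}\to EG^{(l+1)}$ is nonequivariantly null-homotopic. ∎

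## 7. The counterexamples

Put $d=n+1$ and $t=(d-1)(n-1)$. Let $F$ be the space of ordered configurations of $n$ points in $\mathbb R^d$. It has the homotopy type of a finite free $G$-complex. We use the following standard facts.

1. The homology of $F$ is free and lies in degrees $0,d-1,2(d-1),\dots,t$. The group $H_t(F)$ is spanned by the multilinear iterated Browder brackets and is free of rank one over $\mathbb Z\Sigma_{n-1}$. The Hurewicz map of a $d$-fold loop space takes adjoints of Whitehead products to Browder brackets, up to sign [Co].

2. For connected $X$ there is a natural stable James–Hopf map
$$H:\Omega^d\Sigma^dX\to\Omega^\infty\Sigma^\infty(F_+\wedge X^{\wedge n})_{hG}.$$
It extends the quotient map on the $n$th stage of the configuration filtration [CMT].

3. The $n$th Goodwillie layer of $\Omega^d\Sigma^d$ is $\Omega^\infty(\mathcal D\wedge X^{\wedge n})_{hG}$, where the underlying spectrum of $\mathcal D$ is a wedge of $(n-1)!$ copies of $S^t$. If $X$ is $s$-connected with $s\ge1$, then $\Omega^d\Sigma^dX\to P_n(\Omega^d\Sigma^d)(X)$ is at least $(n+1)s$-connected [Go, Jo].

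The target of $H$ is $n$-homogeneous. So $H$ factors through $P_n$, and its restriction to the $n$th layer is induced by a $G$-map
$$\theta:\mathcal D\to\Sigma^\infty F_+ .$$

**Lemma 7.1.** *The map $\theta$ is an isomorphism on $H_t$.*

*Proof.* Let $X$ be a wedge of $n$ spheres of the same large dimension. A multilinear iterated Whitehead product of the $n$ inclusions into $\Sigma^dX$ vanishes when any one sphere is collapsed. The $n$th cross effect of $P_{n-1}$ is trivial, so the class vanishes in $P_{n-1}$. Its image in $P_n$ therefore comes from the $n$th layer.

By facts 1 and 2, the Hurewicz images of the James–Hopf invariants of these classes span the multilinear summand $H_t(F)$. So $H_t(\theta)$ is a surjection between free abelian groups of the same rank. ∎

*Proof of Theorem C.* Let $M=S^0\cup_qe^1$ be the Moore spectrum. Its identity has order $q$, since $q\neq2$. Define finite free $G$-spectra
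$$W=EG^{(n)}_+\wedge\mathcal D,\qquad Z=F_+\wedge M^{\wedge n}.$$
Using the bottom cell of $M^{\wedge n}$, define
$$f:W\to\mathcal D\to\mathcal D\wedge M^{\wedge n}\xrightarrow{\ \theta\wedge1\ }Z .$$

We claim that $p^{r+k-1}C_*f\ne0$ in $D(\mathbb Z_{(p)}G)$. Let $\mathsf L=H_t(F;\mathbb Z_{(p)})$, so that $C_*\mathcal D=\mathsf L[t]$ by Lemma 7.1. By Proposition 5.1, it is enough to show that both maps
$$\operatorname{Hom}(\mathsf L[t],\mathsf L[t]\otimes\mathsf C^{\otimes n})\to\operatorname{Hom}(\mathsf L[t],C_*Z)\to\operatorname{Hom}(C_*W,C_*Z)$$
are injective. For the first, the cofibre of $\theta\wedge M^{\wedge n}$ has homology in degrees at most $t-(d-1)+n=t$. So it receives no nonzero map from $\mathsf L[t+1]$. For the second, the cofibre of $W\to\mathcal D$ is $(t+n+1)$-connective, while $C_*Z$ has homology in degrees at most $t+n$. This proves the claim.

Let $K$ be the dual of $W$. Since $W$ is finite free, $[W,-]^G\cong\pi_0(K\wedge-)_{hG}$. By the claim, Theorem 6.1 applies to $\xi=p^{r+k-1}f$. It gives a finite spectrum $Y$ and a class
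$$\eta=\phi_*(\mathrm{id}_W)\in\pi_w(Y^{\wedge n}\wedge W)_{hG}\qquad\text{with}\qquad p^{r+k-1}f_*\eta\ne0 .$$
By Lemma 6.2, for $N$ divisible by $N_0$ there is a class with the same property in $\pi_{w+Nn}\big((\Sigma^NY)^{\wedge n}\wedge W\big)_{hG}$.

For large $N$, the spectrum $\Sigma^NM\wedge Y$ is the suspension spectrum of a finite complex $X_N$ with cells in dimensions $N+O(1)$. This complex is in the stable range, so $q$ kills its identity. Since $f$ factors through $\theta\wedge M^{\wedge n}$, we obtain
$$\beta\in\pi_{w+Nn}(\mathcal D\wedge X_N^{\wedge n})_{hG}\qquad\text{with}\qquad p^{r+k-1}\theta_*\beta\ne0 .$$

By fact 3, the map $\Omega^d\Sigma^dX_N\to P_n(\Omega^d\Sigma^d)(X_N)$ is $\big((n+1)N-O(1)\big)$-connected. For large $N$ this exceeds $w+Nn$. So the image of $\beta$ in $P_n$ lifts to a class
$$\alpha\in\pi_{w+Nn}(\Omega^d\Sigma^dX_N)=\pi_{w+Nn+d}(\Sigma^dX_N).$$
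We have $H_*\alpha=\theta_*\beta$, and hence $p^{r+k-1}\alpha\ne0$. The group containing $\alpha$ is a finite $p$-group, so it has an element of order $p^{r+k}$.

Let $X$ be the wedge of $\Sigma^dX_N$ with a high-dimensional mod $q$ Moore space. It is a finite double suspension whose identity has order exactly $q$. Given a large $s$, we can choose a multiple $N\le s+O(1)$ of $N_0$ for which $X$ is $s$-connected. The element then lies in degree $w+Nn+d\le p^ks+O(1)$. ∎
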